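\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\SSu}{\mathrm{SS}}
\newcommand{\fil}{\mathrm{fil}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\Spec}{Spec}

\title{Involutivity modulo $p$ and multiplicities of characteristic cycles}
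\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the integers which occur as the multiplicity of a given cone in the characteristic cycle of an \'etale sheaf, on a smooth variety of any dimension in characteristic $p>0$. They are the multiples of a power of $p$, which is defined by the Liouville form and does not depend on $\ell$. In particular, characteristic cycles are Lagrangian modulo $p$. We deduce that the singular support of a perverse sheaf on a projective space is a union of conormal varieties once $p$ exceeds an explicit bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{\label{intro1}} In \cite{Bei}, Beilinson defines the singular support $\SSu(\F)$ of a constructible complex $\F$ on a smooth connected variety $X$ of dimension $n$ over an algebraically closed field $k$. He shows that it is a finite union of \textit{cones}, by which we mean irreducible closed conical subsets of dimension $n$ in $T^*X$. Saito's characteristic cycle
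$$
\CC(\F) = \sum_C m_C(\F) [C]
$$
is the unique integral combination of these cones such that the Milnor formula
\begin{equation}\label{milnor}
-\dimtot R\Phi_f(\F)_u = (\CC(\F), df)_u
\end{equation}
holds whenever $f$ is a function on an \'etale $X$-scheme and $u$ is an isolated characteristic point, that is, an isolated point of $df^{-1}(\SSu(\F))$ \cite[Th. 5.9, 5.18]{Sai}.

Our coefficient field is $\Lambda = \overline{\mathbb{F}}_\ell$, with $\ell$ invertible in $k$, and all complexes are defined over a finite subfield. The results also hold over $\overline{\mathbb{Q}}_\ell$, cf. \ref{ladic}.

\subsection{\label{intro2}} In characteristic $0$, the involutivity theorem says that the components of $\SSu(\F)$ are Lagrangian, hence are conormal varieties \cite{KS}. From now on $k$ has characteristic $p>0$, and this is then false. For instance, let $\F$ be the Artin-Schreier sheaf of the function $y/x^{2p}$, extended by zero to $\A^2$. The multiples of $dy$ along the line $x=0$ form a non Lagrangian component of $\SSu(\F)$, of multiplicity $2p$. Deligne even showed that on a surface every cone is a component of some singular support, cf. \cite{Bei}.

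This leaves open whether some form of involutivity survives in the multiplicities. For a given cone $C$, the integers $m_C(\F)$ form a subgroup of $\Z$ as $\F$ varies, and the problem which we solve here is to find this subgroup.

\subsection{\label{intro3}} Let $C$ be a cone other than the zero section, and let $\PP(C)$ be its image in the bundle $\PP(T^*X)$ of cotangent lines. The Liouville form defines a contact form on $\PP(T^*X)$. Consider the dominant generically finite morphisms $Y \to \PP(C)$, with $Y$ smooth and connected, along which the contact form pulls back to zero. We define the \textit{index} $\ind(C)$ as the greatest common divisor of their degrees. It is a power of $p$, and it equals $1$ exactly when $C$ is Lagrangian (cf. \ref{propindex}). The zero section has index $1$ by convention.

\begin{teo}[Prop. \ref{divisibility}, \ref{existence}]\label{main} Let $C$ be a cone in $T^*X$. An integer is equal to $m_C(\F)$ for some constructible complex $\F$ on $X$ if and only if it is divisible by $\ind(C)$.
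\end{teo}

\begin{cor}\label{invol} Let $\F$ be a constructible complex on $X$. If the symplectic form has generic rank $2r$ on a cone $C$, then $p^r$ divides $m_C(\F)$. In particular, the reduction of $\CC(\F)$ modulo $p$ is a Lagrangian cycle.
\end{cor}

This follows from Theorem \ref{main} and Proposition \ref{propindex}. On a surface, every non Lagrangian cone has index $p$. In dimension $n$, all the values $1,p,\dots,p^{n-1}$ occur, and the index is not determined by $r$ (cf. \ref{examples}).

\subsection{\label{intro4}} It follows that the characteristic $0$ statement is valid for sheaves which are small compared to $p$. For a complex $\F$ on $\PP^n$, let $\chi_b(\F)$ be the Euler characteristic of its restriction to a general linear subspace of codimension $b$, with $\chi_{n+1}(\F)=0$.

\begin{teo}[Prop. \ref{conormal}]\label{main2} Let $\F$ be a perverse sheaf on $\PP^n$ such that
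$$
|\chi_b(\F) - 2\chi_{b+1}(\F) + \chi_{b+2}(\F)| < p
$$
for $0 \leq b < n$. Then every component of $\SSu(\F)$ is the conormal variety of a closed subvariety of $\PP^n$.
\end{teo}

For an $\ell$-adic sheaf, the hypothesis holds if $p > 4c(\F)$, where $c(\F)$ is the complexity of \cite{SFFK}. For a fixed family of exponential sums defined over $\Z$, the complexities of the perverse constituents are bounded independently of $p$ and $\ell$ \cite[\S 6, \S 7]{SFFK}. Theorem \ref{main2} thus applies to them for all large $p$, although these sheaves do not come from characteristic $0$.

\subsection{\label{intro5}} The closest earlier divisibility results known to us concern characters of rank one. Kato's formula \cite{Ka} shows that a refined Swan conductor without residue forces the conductor to be divisible by $p$, and the forms which occur as refined Swan conductors are described in \cite{KLS}. Theorem \ref{main2} can be compared with Bitoun's theorem that the $p$-supports of a holonomic $D$-module are Lagrangian for large $p$ \cite{Bit}.

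To prove divisibility, we use Laumon's stationary phase \cite{Lau} to express $m_C(\F)$ as the dimension of a virtual Galois representation of the local field of $C$ at infinity. A small translation twists this representation by a character given by the Liouville form. Measuring ramification by such translations is an idea of Abbes and Saito \cite{AS}. We then pass to rank one through monomial representations, as in the classical proof of the integrality of Artin conductors. For existence, we use the Radon transform in the manner of \cite{Bei} and \cite{Sai}, together with an inseparable version of the generating families of contact geometry.

Theorem \ref{main} treats one cone at a time. We do not prove that every cycle whose multiplicities satisfy these divisibilities is a characteristic cycle.

\subsection{\label{intro6}} Section \ref{secindex} contains the elementary properties of the index. The Galois representations attached to a cone are constructed in Section \ref{secphase}. The two halves of Theorem \ref{main} are proved in Sections \ref{secdiv} and \ref{secexist}, and Theorem \ref{main2} is deduced in Section \ref{secconormal}.

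\section{The index of a cone \label{secindex}}

Until the end of Section \ref{secexist}, we fix a cone $C$ in $T^*X$ other than the zero section, and we denote by $\kappa$ the function field of $\PP(C)$. It has transcendence degree $n-1$ over $k$. All differentials are taken relative to $k$.

\subsection{\label{coord}} Let $x_1,\dots,x_n$ be \'etale coordinates on an open subset of $X$ which meets the image of $C$, and let $\xi_1,\dots,\xi_n$ be the dual coordinates on $T^*X$. Choose a non zero element $s$ of $k(C)$ which is homogeneous of degree $1$, so that $k(C) = \kappa(s)$. The restrictions $a_i$ of $x_i$ and $b_i$ of $\xi_i/s$ to $C$ belong to $\kappa$. We set
$$
\theta = \sum_{i} b_i \, da_i \in \Omega_\kappa .
$$
The Liouville form restricts on $C$ to $s\theta$, and the symplectic form to
$$
\omega = ds \wedge \theta + s\, d\theta .
$$
Hence $C$ is Lagrangian if and only if $\theta = 0$. We say that a finite extension $\lambda$ of $\kappa$ \textit{kills} $\theta$ if the image of $\theta$ in $\Omega_\lambda$ is zero. By definition, $\ind(C)$ is the greatest common divisor of the degrees of these extensions.

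\begin{prop}\label{propindex} Let $2r$ be the rank of $\omega$. Then $\ind(C) = p^j$ with $r \leq j \leq n-1$. Moreover $j=0$ if and only if $C$ is Lagrangian.
\end{prop}

The extension $\kappa^{1/p}$ has degree $p^{n-1}$ and kills $\theta$. Let $\lambda$ be any extension which kills $\theta$, and let $p^i$ be its inseparable degree. It is obtained from a separable extension by $i$ successive extractions of $p$-th roots, so the kernel $N$ of $\lambda \otimes_\kappa \Omega_\kappa \to \Omega_\lambda$ has dimension at most $i$. Both $\theta$ and $d\theta$ vanish over $\lambda$. Therefore $\omega$ lies in the ideal of the exterior algebra generated by $N$, and its rank is at most $2i$. This gives $r \leq j$. Finally, $r \geq 1$ if $\theta \neq 0$, while the trivial extension kills $\theta$ if $\theta = 0$.

\begin{rema}\label{examples} Any non zero rational $1$-form $\theta$ in $x_1,\dots,x_{n-1}$ arises in this way, from the cone which it spans along the divisor $x_n=0$ of $\A^n$.
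\begin{enumerate}
\item If $\theta = dx_1 + x_2\,dx_3 + \dots + x_{2r-2}\,dx_{2r-1}$, then $\omega$ has rank $2r$, and the $p$-th roots of $x_1,x_3,\dots,x_{2r-1}$ kill $\theta$. The index is $p^r$.
\item Let $\theta = \sum_{i \leq j} c_i \dlog x_i$, where $c_1,\dots,c_j$ in $k$ are linearly independent over $\mathbb{F}_p$. An extension which kills $\theta$ also kills its iterated images under the Cartier operator, and these span the same space as $dx_1,\dots,dx_j$. The index is $p^j$, whereas $\omega$ has rank $2$.
\end{enumerate}
\end{rema}

\section{Stationary phase \label{secphase}}

We fix a non trivial character $\psi : \mathbb{F}_p \to \Lambda^\times$, and we write $\Lc_\psi\{g\}$ for the Artin-Schreier sheaf of a function $g$. The absolute Galois group of a field $K$ is denoted by $G_K$.

\subsection{\label{facts}} We use the following results on nearby cycles.
\begin{enumerate}
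\item Over a henselian trait, nearby cycles preserve constructibility and commute with every surjective morphism of henselian traits \cite[Th. finitude, 3.2, 3.7]{SGA412}.
\item Let $g : Z \to S$ be a morphism of varieties, and let $\G$ be a constructible complex on $Z$ which is universally locally acyclic outside a closed subset quasi-finite over $S$. Let $g_{(z)}$ be the induced morphism of strict localizations at a geometric point $z$. Then $Rg_{(z)*}\G$ is constructible, and its formation commutes with every base change on $S$ \cite[Prop. 6.1]{Org}, \cite[Prop. 2.8]{Sai}.
\end{enumerate}
We also use that $\CC$ is additive, and commutes up to sign with smooth pullback \cite[Prop. 5.17]{Sai}. It commutes with extension of the algebraically closed base field as well. Indeed, this holds for $\SSu$ by \cite[Th. 1.4]{Bei}, and the multiplicities are then compared by applying (1) and \eqref{milnor} to functions defined over $k$.

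\begin{prop}\label{rank} Let $Z$ be a smooth variety over an algebraically closed extension $k'$ of $k$, and let $\G$ be a constructible complex on $Z$. Let $f$ be a function with an isolated characteristic point $u$, such that $f(u)=0$. Then the stalk at $u$ of the nearby cycles of $\G \otimes \Lc_\psi\{f/t\}$ over $k'[[t]]$ has Euler characteristic $(\CC(\G),df)_u$.
\end{prop}

By \ref{facts}(1) we may replace $k'[[t]]$ by the henselization of $k'[t]$ at the origin. Let $y$ be the coordinate on the target of $f$, and let $\N = Rf_{(u)*}\G$. This is a complex on the strict localization of the $y$-line, with special stalk $\G_u$ and geometric generic stalk $R\Psi_f(\G)_u$. Let $T$ be the geometric generic fiber, over the henselized $t$-line, of the strict localization of the $(y,t)$-plane at the origin.

The function $f$ is universally locally acyclic on a punctured neighbourhood of $u$. By \ref{facts}(2) and the projection formula, the stalk under consideration is
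$$
R\Gamma(T, \N \otimes \Lc_\psi\{y/t\}).
$$
Its Euler characteristic is additive in $\N$. For a sheaf supported at $y=0$, it is the dimension of the stalk. For the extension by zero of a Galois representation $V$, the cohomology is the local Fourier transform of $V$ placed in degree $1$, which has dimension $\dimtot V$ \cite[2.4.2, 2.4.3]{Lau}. Laumon works over $\overline{\mathbb{Q}}_\ell$, and the equality of Euler characteristics over $\Lambda$ follows because $V$ lifts to a virtual representation \cite[Th. 33]{Ser}. Altogether we obtain
$$
\dim \G_u - \dimtot R\Psi_f(\G)_u = -\dimtot R\Phi_f(\G)_u,
$$
and we conclude by \eqref{milnor}.

\subsection{\label{phase}} Let $\F$ be a constructible complex on $X$, and assume that $C$ is a component of $\SSu(\F)$. We shrink $X$ so that the coordinates of \ref{coord} are defined everywhere.

After a general linear change of coordinates over $k$, there is an integer $h$ such that
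\begin{equation}\label{etale}
x_1,\dots,x_h,\xi_{h+1},\dots,\xi_n
\end{equation}
are \'etale coordinates at the generic point of $C$. Indeed, the generic tangent space of $C$ maps to the tangent space of $X$ with an image of some dimension $h$ and a kernel of dimension $n-h$. We need $x_1,\dots,x_h$ to be coordinates on this image, and $\xi_{h+1},\dots,\xi_n$ to be coordinates on this kernel. Each of these requirements is a non empty open condition on the change of coordinates.

Let $X' = X \times \A^h$, with additional coordinates $z_1,\dots,z_h$, and let $\F'$ be the pullback of $\F$. Let $C'$ be the product of $C$ with the zero section of $T^*\A^h$. On $X'_\kappa$ we consider the function
$$
f = \sum_{i=1}^n b_i (x_i - a_i) + \sum_{i=1}^h z_i (x_i - a_i)
$$
and the rational point $u = (a,0)$, where $a$ is the natural $\kappa$-point of $X$.

We have $f(u)=0$ and $df(u) = \sum b_i\,dx_i$. The point $(a,b)$ of $C$ differs from the generic point by a homothety. Hence it lies on no other component of $\SSu(\F)$, and the functions \eqref{etale} are \'etale coordinates on $C$ at this point.

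The section $df$ is transversal to $C'$ at $u$. To see this, let $(\dot x,\dot z)$ be a tangent vector at $u$ whose image is tangent to $C'$. Then $\dot x_i = 0$ for $i \leq h$, and the vector $(\dot x, \dot \xi)$ with $\dot\xi = (\dot z_1,\dots,\dot z_h,0,\dots,0)$ is tangent to $C$. The latter is annihilated by the differentials of \eqref{etale}, so it is zero. Over an algebraic closure of $\kappa$, the point $u$ is therefore an isolated characteristic point, and
$$
(\CC(\F'),df)_u = \pm m_C(\F).
$$

\subsection{\label{rep}} Let $t = 1/s$, let $K = \kappa((t))$ and let $\Ow_K = \kappa[[t]]$. Consider the nearby cycles of $\F' \otimes \Lc_\psi\{f/t\}$ on $X'$ over $\Ow_K$, and let $E^q$ be the $q$-th cohomology group of their stalk above $u$. Since $u$ is rational, $E^q$ is a finite dimensional representation of $G_K$, with finite image. By \ref{facts}(1), \ref{rank} and \ref{phase}, we have
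\begin{equation}\label{euler}
\sum_q (-1)^q \dim E^q = \pm m_C(\F).
\end{equation}

\begin{prop}\label{translation} Let $R$ be a complete discrete valuation ring with fraction field $M$. Let $\sigma_0,\sigma_1 : \Ow_K \to R$ be injective local $k$-homomorphisms such that
$$
\sigma_1(t)^{-1} - \sigma_0(t)^{-1} \in R \quad \text{and} \quad \sigma_1(c) - \sigma_0(c) \in \sigma_0(t) R \ \text{ for all } c \in \kappa.
$$
Then we have an isomorphism of representations of $G_M$
$$
\sigma_1^* E^q \simeq \sigma_0^* E^q \otimes \Lc_\psi\{-\gamma\}, \quad \text{where } \gamma = \sum_i \sigma_0(b_i/t)\bigl(\sigma_1(a_i) - \sigma_0(a_i)\bigr) \in R.
$$
\end{prop}

The sections $\sigma_0(u)$ and $\sigma_1(u)$ of $X'_R$ meet the special fiber at the same rational point $\overline{u}$. By \ref{facts}(1), the representation $\sigma_j^*E^q$ is computed by the nearby cycles of $\F' \otimes \Lc_\psi\{\sigma_j(f/t)\}$ above $\overline{u}$.

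As a polynomial in $x$ and $z$, the function $f/t$ has coefficients in $t^{-1}\kappa$. The hypotheses then show that $g = \sigma_1(f/t) - \sigma_0(f/t)$ has coefficients in $R$. Thus $\Lc_\psi\{g\}$ is lisse on the whole of $X'_R$, and tensoring with it twists the stalk of the nearby cycles by the unramified character $\Lc_\psi\{g(\overline{u})\}$. Finally,
$$
g(\sigma_0(u)) = \sum_i \sigma_1(b_i/t)\bigl(\sigma_0(a_i) - \sigma_1(a_i)\bigr)
$$
is congruent to $-\gamma$ modulo the maximal ideal of $R$.

\section{Divisibility of the multiplicities \label{secdiv}}

The field $K$ and the representations $E^q$ are those of \ref{rep}.

\subsection{\label{kato}} We first recall Kato's refined Swan conductor. Let $M$ be a complete discretely valued field over $k$, with valuation $\ord$, maximal ideal $\m$, and residue field finitely generated over $k$. Let $\Omega_M^+$ be the $\Ow_M$-lattice in $\Omega_M$ generated by $\dlog M^\times$. For an integer $N$, the Witt vectors $w = (w_0,\dots,w_{m-1})$ such that $p^{m-1-i}\ord(w_i) \geq -N$ for all $i$ form a subgroup $\fil_N$ of $W_m(M)$. The map
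$$
Dw = \sum_{w_i \neq 0} w_i^{p^{m-1-i}} \dlog w_i
$$
is additive and sends $\fil_N$ to $\m^{-N}\Omega_M^+$.

We identify $H^1(M,\Z/p^m)$ with $W_m(M)/(F-1)W_m(M)$. The Swan conductor of a class is the least $N \geq 0$ such that it has a representative in $\fil_N$. Suppose that $N \geq 1$ and that a class is represented by $w$ in $\fil_N$. Then the image of $Dw$ in $\m^{-N}\Omega^+_M/\m^{1-N}\Omega^+_M$ depends only on the class, and it is non zero if and only if the Swan conductor equals $N$ \cite[\S 3]{Ka}, \cite[Prop. 10.7]{AS}. In the latter case this image is called the refined Swan conductor. A class represented by $w$ in $\fil_0 = W_m(\Ow_M)$ is unramified, and is given by the reduction of $w$ modulo $\m$.

\subsection{\label{tau}} Let $L$ be a finite separable extension of $K$, with residue field $\lambda$ and ramification index $e = \ord(t)$. Let $y_1$ be a uniformizer of $L$, and let $y_2,\dots,y_n$ be units lifting a separating transcendence basis of $\lambda$ over $k$. The forms $\dlog y_j$ are a basis of $\Omega_L^+$. We identify $\Omega_\lambda$ with the subspace of $\Omega^+_L/\m_L\Omega^+_L$ spanned by those with $j \geq 2$. For a unit $c$, the class of $dc$ is then the differential of the residue of $c$.

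Let $M$ be the completion of $L(v_1,\dots,v_n)$ for the Gauss valuation. It has uniformizer $y_1$ and residue field $\lambda(v)$, and the forms $\dlog y_j$ and $dv_j$ are a basis of $\Omega_M^+$. Every finite extension of $L$ remains a field after tensoring with $M$, so $G_M \to G_L$ is surjective. For $\alpha = \sum c_j \dlog y_j$ in $\Omega_L$, we set $\langle \alpha, v\rangle = \sum c_j v_j$.

The ring $\Ow_L$ is the completion of a local ring which is essentially \'etale over $k[y_1,\dots,y_n]$. Hence there is a unique local $k$-homomorphism $\tau : \Ow_L \to \Ow_M$ such that
$$
\tau(y_j) = y_j(1 + t v_j)
$$
and which induces the inclusion on residue fields. It agrees with the inclusion modulo $t$. For every $c$ in $L^\times$ we have
\begin{equation}\label{taylor}
\tau(c)/c \equiv 1 + t\langle \dlog c, v \rangle \pmod{t\m_M}.
\end{equation}
This is clear for $c = y_j$. It follows for all units, since $c \mapsto (\tau(c) - c)/t$ is a derivation on $\Ow_L$ modulo $\m_M$, and then for all $c$ by multiplicativity.

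\begin{lem}\label{witt} For $w$ in $\fil_N W_m(L)$, we have
$$
\tau(w) - w \equiv V^{m-1}\bigl(t\langle Dw, v\rangle\bigr) \pmod{\fil_{N-e-1}W_m(M)}.
$$
\end{lem}

This computation is essentially in \cite{AS}, and we repeat it for the reader's convenience. Write $[1+U] - 1 = \sum_j V^j[P_j(U)]$ in $W(\Z[U])$. Comparing ghost components modulo $U^2$ gives $P_j(U) \in U + U^2\Z[U]$. Write also $\tau(w_i) = w_i(1+u_i)$, with $\ord(u_i) \geq e$. Since $w = \sum_i V^i[w_i]$, we obtain
$$
\tau(w) - w = \sum_{i+j \leq m-1} V^{i+j}\bigl[w_i^{p^j}P_j(u_i)\bigr].
$$
The terms with $i+j < m-1$ lie in $\fil_{N-pe}$, hence in $\fil_{N-e-1}$. By \eqref{taylor}, the terms with $i+j = m-1$ add up to $V^{m-1}(t\langle Dw,v\rangle)$ modulo $\fil_{N-e-1}$.

\begin{prop}\label{character} Assume that the restriction of $E^q$ to $G_L$ contains a character $\chi$ whose order is a power of $p$. Then $\ind(C)$ divides $[L:K]$.
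\end{prop}

By \eqref{taylor}, Proposition \ref{translation} applies with $\sigma_0$ the inclusion of $\Ow_K$ in $\Ow_M$ and $\sigma_1$ the restriction of $\tau$, and we have $\gamma \equiv \langle \theta, v\rangle$ modulo $\m_M$. Thus $\tau^*\chi \otimes \Lc_\psi\{\langle\theta,v\rangle\}$ is contained in $\sigma_0^*E^q$. Since $G_M \to G_L$ is surjective, it is the restriction of a character $\chi'$ of $G_L$ of the same order.

Choose $m \geq 1$ such that $\chi^{p^m}=1$, and an embedding of $\Z/p^m$ in $\Lambda^\times$ extending $\psi$. Let $N$ and $N'$ be the Swan conductors of $\chi$ and $\chi'\chi^{-1}$. We represent these two characters by $w$ in $\fil_N W_m(L)$ and $w'$ in $\fil_{N'}W_m(L)$. In $H^1(M,\Z/p^m)$ we then have
\begin{equation}\label{key}
\tau(w) - w = w' - V^{m-1}\langle \theta, v\rangle .
\end{equation}
The last term lies in $\fil_0$. Hence the right hand side has Swan conductor $N'$, and if $N' \geq 1$ its refined Swan conductor is given by $Dw'$, which involves none of the $dv_j$. We now argue in three steps.

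\begin{enumerate}
\item We have $N \leq e$. Suppose otherwise, and write $t\langle Dw,v\rangle = \sum_j h_jv_j$ with $h_j$ in $L$. The least valuation of the $h_j$ is $e-N<0$. By Lemma \ref{witt}, the left hand side of \eqref{key} lies in $\fil_{N-e}$, and its image by $D$ has the same leading term as $d(\sum_j h_jv_j)$. The coefficient of $dv_j$ in this form is $h_j$. So the left hand side has Swan conductor $N-e$, and its refined Swan conductor involves some $dv_j$. This is a contradiction.

\item We have $t\,Dw \equiv -\theta$ modulo $\m_L\Omega_L^+$. Indeed, by (1) we may apply Lemma \ref{witt} to $w$ as an element of $\fil_e$. The left hand side of \eqref{key} is thus unramified, so that $N'=0$, and \eqref{key} becomes an equality in $H^1(\lambda(v),\Z/p^m)$. Over $\overline{\lambda}(v)$ the class of $w'$ is trivial. As $V^{m-1}$ is injective on $H^1(-,\Z/p)$, the reduction of the linear form $\langle t\,Dw + \theta, v\rangle$ can be written $g^p - g$ with $g$ in $\overline{\lambda}(v)$. A non zero linear form has a simple pole along the hyperplane at infinity, and $g^p-g$ has no simple pole. This reduction is therefore zero.

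\item Let $p^\nu$ be the largest power of $p$ dividing $e$. Only the indices $i$ with $p^{m-1-i}\ord(w_i) = -e$ contribute to $t\,Dw$ modulo $\m_L\Omega^+_L$, and they satisfy $0 \leq m-1-i \leq \nu$. For such an index, write $w_i = c_i\, y_1^{\ord(w_i)}$. Its contribution is a non zero multiple of
$$
\ord(w_i)\dlog y_1 + \dlog \overline{c}_i .
$$
The integer $\ord(w_i)$ is prime to $p$ exactly when $m-1-i = \nu$. Since the class of $\theta$ lies in $\Omega_\lambda$, step (2) excludes this case. Hence the image of $\theta$ in $\Omega_\lambda$ is a linear combination of at most $\nu$ forms $d\overline{c}_i$.
\end{enumerate}

Adjoining the $p$-th roots of these $\overline{c}_i$ to $\lambda$ gives an extension of $\kappa$ which kills $\theta$. Its degree divides $p^\nu[\lambda:\kappa]$, which in turn divides $e[\lambda:\kappa] = [L:K]$. This proves Proposition \ref{character}.

\begin{prop}\label{divisibility} For every constructible complex $\F$ on $X$, the multiplicity $m_C(\F)$ is divisible by $\ind(C)$.
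\end{prop}

There is nothing to prove unless $C$ is a component of $\SSu(\F)$. By \eqref{euler}, it is then enough to show that $\ind(C)$ divides $\dim E^q$ for each $q$. Let $G$ be the finite image of $G_K$ in $\mathrm{GL}(E^q)$, and let $P$ be a $p$-Sylow subgroup of $G$. As $P$ is a $p$-group and $\Lambda$ is algebraically closed of characteristic different from $p$, the restriction of $E^q$ to $P$ is a direct sum of representations induced from characters of subgroups $P_\alpha$. In particular
$$
\dim E^q = \sum_\alpha [P:P_\alpha].
$$
Proposition \ref{character}, applied to the fixed field of $P_\alpha$, shows that $\ind(C)$ divides $[G:P][P:P_\alpha]$. Since $\ind(C)$ is a power of $p$, it divides $[P:P_\alpha]$.

\section{Sheaves with prescribed multiplicity \label{secexist}}

\begin{prop}\label{existence} There exists a constructible complex $\F$ on $X$ such that $m_C(\F) = \ind(C)$.
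\end{prop}

If $n=1$, then $C$ is a cotangent fiber and a skyscraper sheaf will do. Let $n \geq 2$, and let $\lambda$ be an extension of $\kappa$ of degree $d$ which kills $\theta$. The rest of this section produces an integer $c \geq 0$ and, for every $e \geq 2$, a complex with multiplicity $\pm e^c d$ along $C$. The multiplicities form a group, so the cases $e=2$ and $e=3$ show that $d$ is a multiplicity. Varying $\lambda$ then gives the result.

\subsection{\label{radon}} We first reduce to the case where $X = \A^n$ and $\PP(C) \to X$ is generically finite onto its image. Multiplicities are preserved by \'etale pullback. They are also preserved by extension by zero from an open subset which meets the image $B$ of $C$ in $X$.

Since $\dim B < n$, the primitive element theorem allows us to choose \'etale coordinates, near a general point of $B$, whose restrictions generate $k(B)$. They map $C$ birationally onto a cone of $T^*\A^n$, compatibly with the Liouville forms. We may thus take $X=\A^n$.

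After an affine change of coordinates, $\PP(C)$ contains the point $(0,[dx_1])$. Let $g$ be a general polynomial of degree at most $3$ in $x' = (x_2,\dots,x_n)$, vanishing to order $2$ at the origin. At any point $x' \neq 0$, the $1$-jet of such a polynomial can be prescribed arbitrarily. This amounts to $n$ conditions, while $\dim \PP(C) = n-1$. So $(0,[dx_1])$ is the only point of $\PP(C)$ which is conormal to the hypersurface $x_1 = g$. We replace $x_1$ by $x_1-g$. The map from $\PP(C)$ to the dual projective space $\check{\PP}^n$ now has a fiber reduced to one point, hence is generically finite onto its image.

Both $\PP(T^*\PP^n)$ and $\PP(T^*\check{\PP}^n)$ are identified with the incidence variety $\sum x_i\xi_i=0$, in homogeneous coordinates. Their contact structures agree, because $\sum \xi_i\,dx_i = -\sum x_i\,d\xi_i$ on this variety. Under this identification, a complex and its Radon transform have the same projectivized characteristic cycle, up to sign \cite[Cor. 7.5]{Sai}. We can therefore replace $X$ by a suitable affine chart of $\check{\PP}^n$, which completes the reduction. The closure of the image of $C$ is now a prime divisor $B$ of $X = \A^n$.

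\subsection{\label{family}} After permuting the coordinates, the generic point of $\PP(C)$ is the line spanned by $dx_1 - \sum_{j \geq 2} q_j\,dx_j$ at the point $(a_1,\dots,a_n)$, with $a_i,q_j$ in $\kappa$. That $\lambda$ kills $\theta$ means that
\begin{equation}\label{legendre}
da_1 = \sum_{j \geq 2} q_j \, da_j \quad \text{in } \Omega_\lambda .
\end{equation}
Choose a subset $I$ of $\{2,\dots,n\}$ such that $(da_i)_{i \in I}$ is a basis of the span $A$ of $da_2,\dots,da_n$ in $\Omega_\lambda$, and let $J$ be its complement in $\{2,\dots,n\}$. Then $\Omega_\lambda/A$ has dimension $|J|$. Choose a subset $J_0$ of $J$ such that $(dq_j)_{j \in J_0}$ is a basis of the span of $(dq_j)_{j \in J}$ in $\Omega_\lambda/A$. We set $J_1 = J \setminus J_0$ and $c = |J_1|$, and we choose elements $(y_j)_{j \in J_1}$ of $\lambda$ such that
\begin{equation}\label{basis}
(da_i)_{i \in I}, \quad (dq_j)_{j \in J_0}, \quad (dy_j)_{j \in J_1}
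\end{equation}
is a basis of $\Omega_\lambda$.

Let $Y$ be a smooth affine variety with function field $\lambda$. After shrinking it, all these functions are regular and \eqref{basis} is a basis of $\Omega_Y$. We also arrange that $Y$ is quasi-finite over $X$, and finite flat over a smooth open subset of $\PP(C)$.

Fix $e \geq 2$. Let $H = Y \times \A^J$, with coordinates $(w_j)_{j \in J}$ on the second factor. We define $\pi = (\pi_1,\dots,\pi_n) : H \to X$ by
$$
\pi_1 = a_1 + \sum_{j \in J} q_jw_j + \sum_{j \in J_1} y_jw_j^e, \qquad \pi_i = a_i \ \ (i \in I), \qquad \pi_j = a_j + w_j \ \ (j \in J).
$$
The forms $d\pi_2,\dots,d\pi_n$ span the same module as $(da_i)_{i \in I}$ and $(dw_j)_{j \in J}$. Together with $(dq_j)_{j \in J_0}$ and $(dy_j)_{j \in J_1}$, they form a basis of $\Omega_H$. By \eqref{legendre}, we have
$$
d\pi_1 = \sum_{j \geq 2} q_j\,d\pi_j + \sum_{j \in J} w_j\,dq_j + \sum_{j \in J_1} \bigl( w_j^e\,dy_j + e\,y_jw_j^{e-1}dw_j \bigr).
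$$
In the above basis, this reads
\begin{equation}\label{dpi}
d\pi_1 = \sum_{j \geq 2} Q_j\,d\pi_j + \sum_{j \in J_0} (w_j + l_j)\,dq_j + \sum_{j \in J_1} w_j^e\,dy_j,
\end{equation}
where $Q_j$ restricts to $q_j$ on $Y \times \{0\}$, and each $l_j$ is a linear form in $(w_i)_{i \in J_1}$.

Let $\Sigma$ be the closed subscheme of $H$ defined by $(w_j+l_j)_{j \in J_0}$ and $(w_j^e)_{j \in J_1}$. Its support is $Y \times \{0\}$, which we identify with $Y$, and $\Ow_\Sigma$ is a successive extension of $e^c$ copies of $\Ow_Y$. By \eqref{dpi}, the morphism $\pi$ is smooth outside $Y$. Hence \ref{facts}(2) applies to $\pi$ and the constant sheaf.

\subsection{\label{globalize}} Let $\overline{\kappa}$ be an algebraic closure of $\kappa$. The point $a = (a_1,\dots,a_n)$ of $X(\overline{\kappa})$ lies above the generic point of $B$, so the strict localization $X_{(a)}$ is a trait. On it we consider the constructible complex
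$$
\N = \bigoplus_{y} R\pi_{(y)*}\Lambda,
$$
where $y$ runs over the finite set of points of $Y(\overline{\kappa})$ above $a$. We claim that there is a constructible complex $\G$ on $X$ whose restriction to $X_{(a)}$ has the same class as $\N$ in the Grothendieck group.

Let $K_B$ be the completion of $k(X)$ along $B$. The geometric generic stalk of $\N$ is the sum of the stalks of the nearby cycles of $\pi$ at the points $y$. The action of inertia on it thus extends to $G_{K_B}$, with finite image. By Brauer's theorems \cite[Th. 20, 33]{Ser}, the resulting virtual representation is an integral combination of representations induced from characters $\chi$ of finite separable extensions $L$ of $K_B$.

By Krasner's lemma, $L = L_0 \otimes_{k(X)} K_B$ for some finite separable extension $L_0$ of $k(X)$. Since $L_0$ is dense in $L$ and contains $k$, Kummer theory and Artin-Schreier-Witt theory show that $\chi$ extends to a character of finite order of $G_{L_0}$. Our virtual representation therefore extends to $G_{k(X)}$, and defines a virtual lisse sheaf on a dense open subset of $X \setminus B$. We extend it by zero, and we add a multiple of the constant sheaf on $B$ to adjust the special stalk. This proves the claim.

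\subsection{\label{compute}} It remains to compute $m_C(\G)$, which we do over $\overline{\kappa}$. Let
$$
f = (x_1 - a_1) - \sum_{j \geq 2} q_j(x_j - a_j) + g,
$$
where $g$ is a general polynomial of degree at most $3$ vanishing to order $2$ at $a$. Here $a_i$ and $q_j$ are viewed as constants in $\overline{\kappa}$. Counting conditions as in \ref{radon}, we see that the section $df$ meets $C$ in finitely many points. The covector $df(a)$ lies on no cone defined over $k$ other than $C$. So \eqref{milnor} gives
\begin{equation}\label{first}
-\dimtot R\Phi_f(\G)_a = m_C(\G)\,(C,df)_a, \quad \text{with } (C,df)_a > 0.
\end{equation}

By \ref{facts}(2), the complex $\G$ still has the same class as $\bigoplus_y R\pi_{(y)*}\Lambda$ on the strict localization of $X_{\overline{\kappa}}$ at $a$. The Leray spectral sequence then yields
\begin{equation}\label{second}
\dimtot R\Phi_f(\G)_a = \sum_y \dimtot R\Phi_{f\pi}(\Lambda)_y .
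\end{equation}
Let $f_j$ be the pullback to $H_{\overline{\kappa}}$ of $\partial f/\partial x_j$. Then $f_1$ is invertible at $y$. By \eqref{dpi}, the critical scheme of $f\pi$ near $y$ is cut out in $\Sigma$ by the $n-1$ functions $f_1Q_j + f_j$. On $Y$, these functions are the pullbacks of the equations of the section $[df]$ of $\PP(T^*X)$.

These equations form a regular sequence of colength $(C,df)_a$ at the smooth point $[df(a)]$ of $\PP(C)$, and $Y$ is finite flat of degree $d$ near this point. Since $\Ow_\Sigma$ is a successive extension of $e^c$ copies of $\Ow_Y$, the critical scheme is finite at the points $y$, and the sum of its lengths there is $e^c d\,(C,df)_a$.

By Deligne's Milnor formula \cite[XVI, 2.4]{SGA7}, the term of \eqref{second} indexed by $y$ is $(-1)^{\dim H - 1}$ times the length of the critical scheme at $y$. Comparing with \eqref{first}, we obtain
$$
m_C(\G) = (-1)^{\dim H} e^c d.
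$$
This completes the proof of Proposition \ref{existence}, and with it that of Theorem \ref{main}.

\begin{rema}\label{ladic} The characteristic cycle of a $\overline{\mathbb{Q}}_\ell$-complex is that of the reduction of an integral model \cite[\S 5]{UYZ}, so Proposition \ref{divisibility} applies to it. The complex $\G$ is built from constant sheaves and characters of finite order, hence lifts to $\overline{\mathbb{Q}}_\ell$. Theorem \ref{main} therefore holds for $\ell$-adic complexes. The same is true of Theorem \ref{main2}, with $\SSu(\F)$ read as the support of $\CC(\F)$, because a perverse $\overline{\mathbb{Q}}_\ell$-sheaf has an integral model with perverse reduction.
\end{rema}

\section{Conormal varieties \label{secconormal}}

In this section $X = \PP^n$, and $\PP(T^*X)$ is the variety of pairs $(x,H)$ formed by a point and a hyperplane through it. Let $h$ and $\check h$ be the pullbacks of the hyperplane classes of $\PP^n$ and $\check\PP^n$.

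\subsection{\label{degrees}} For a cone $C$ other than the zero section and for $0 \leq b < n$, we set
$$
\delta_b(C) = \PP(C) \cdot h^b \cdot \check h^{\,n-1-b} \geq 0 .
$$
For any constructible complex $\F$, we have the usual pencil formula
\begin{equation}\label{pencil}
\chi_b(\F) - 2\chi_{b+1}(\F) + \chi_{b+2}(\F) = (-1)^b \sum_C m_C(\F)\,\delta_b(C),
\end{equation}
where the zero section is omitted from the sum.

Indeed, let $L' \subset L$ be general linear subspaces of codimensions $b+2$ and $b$. By a dimension count, $\PP(\SSu(\F))$ contains finitely many pairs $(x,H)$ with $x \in L$ and $L' \subset H$, and none of them satisfies $x \in L'$ or $L \subset H$. The subspace $L$ is properly transversal to $\SSu(\F)$. Hence $\CC(\F_{|L})$ is $(-1)^b$ times the image in $T^*L$ of the restriction of $\CC(\F)$ above $L$ \cite[Th. 7.6]{Sai}.

The pairs above correspond to the characteristic points of the pencil of hyperplanes of $L$ with axis $L'$. By the projection formula, the intersection numbers in \eqref{milnor} at these points add up to the right hand side of \eqref{pencil}. On the other hand, the pullback of $\F$ to the blow-up of $L$ along $L'$ has Euler characteristic $\chi_b(\F) + \chi_{b+2}(\F)$. The Grothendieck-Ogg-Shafarevich formula on the base of the pencil now gives \eqref{pencil}.

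\begin{prop}\label{conormal} Let $\F$ be a perverse sheaf on $\PP^n$, and let $0 \leq b<n$ be such that $|\chi_b(\F) - 2\chi_{b+1}(\F) + \chi_{b+2}(\F)| < p$. Let $C$ be a component of $\SSu(\F)$ whose image $B$ in $\PP^n$ has dimension $b$. Then $C$ is the conormal variety of $B$.
\end{prop}

Since $\F$ is perverse, the cycle $\CC(\F)$ is effective and has support $\SSu(\F)$ \cite[Prop. 5.14]{Sai}. The integer $\delta_b(C)$ is the product of $\deg B$ with the degree in $\check\PP^n$ of the generic fiber of $\PP(C) \to B$, so it is positive. Formula \eqref{pencil} therefore gives
$$
0 < m_C(\F)\,\delta_b(C) < p .
$$
In particular $m_C(\F)$ is prime to $p$, and by Corollary \ref{invol} the Liouville form vanishes on $C$.

The geometric multiplicity of the generic fiber of $\PP(C) \to B$ is a power of $p$ which divides $\delta_b(C)$. It is thus equal to $1$, and $C \to B$ is generically smooth. At a general point $(x,\xi)$ of $C$, every tangent vector to $B$ then lifts to $C$, and the vanishing of the Liouville form says that $\xi$ annihilates $T_xB$. So $C$ is contained in the conormal variety of $B$. Both are irreducible of dimension $n$, hence they coincide.

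The only cone whose image is all of $\PP^n$ is the zero section, so Theorem \ref{main2} follows.

\end{document}
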